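\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tO}{\tilde{\Omega}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Enumerative Geometry of HyperK\"ahler Lagrangian Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a tropical/holomorphic correspondence for special Lagrangian torus fibres in hyperK\"ahler manifolds of arbitrary dimension. It applies to Hitchin systems of every rank and to Lagrangian fibrations over projective space whose general singular fibres are of focus-focus type. The counts of holomorphic discs satisfy the Kontsevich-Soibelman wall-crossing formula, are determined by the vanishing cycles, and are computed by finite sums over trees. For rank two Hitchin systems in genus at least three, they coincide with the Donaldson-Thomas invariants of quadratic differentials.
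\end{abstract}

\maketitle

\section{Introduction}

In the proposal of Strominger-Yau-Zaslow \cite{SYZ}, the mirror of a Calabi-Yau manifold is built from a special Lagrangian torus fibration and the holomorphic discs of Maslov index zero bounded by its fibres. Kontsevich-Soibelman \cite{KS1} replaced the discs by a scattering diagram on the base, which grows out of the singular fibres by an algebraic rule. It is a basic problem to show that this diagram really counts discs.

For hyperK\"ahler manifolds more is expected. A holomorphic Lagrangian fibration becomes special Lagrangian after hyperK\"ahler rotation. By the work of Gaiotto-Moore-Neitzke \cite{GMN1,GMN2} and Kontsevich-Soibelman \cite{KS2,KS4}, its disc counts should be BPS indices. That is, they should obey the wall-crossing formula, be computed by trees ending on the discriminant, and agree for Hitchin systems with the Donaldson-Thomas invariants of a $3$-Calabi-Yau category. See Lu \cite{Lu} and Bousseau \cite[Section 4]{Bo} for this conjecture.

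In complex dimension two, Lin proved the tropical/holomorphic correspondence for K3 surfaces \cite{L1} and for complements of smooth anti-canonical divisors in del Pezzo surfaces \cite{L2}. For $\PP^2$ he related it to the sheaf counts of \cite{Bo2}. Other results in this dimension are due to Iacovino \cite{I} and Venugopalan-Woodward \cite{VW}. The computations in higher dimensions that we know of, such as \cite{CLL,AAK}, use a large torus symmetry. In this paper we treat hyperK\"ahler manifolds of any dimension.

Let $\pi:X\to B$ be a holomorphic Lagrangian fibration of a hyperK\"ahler manifold of complex dimension $2n\geq 4$. We assume that it is compact with base $\PP^n$, or conical like a Hitchin system, and that its general singular fibres are of focus-focus type. The precise hypotheses are in Section \ref{sec:fib}.

\begin{thm}(=Theorem \ref{main})
The holomorphic discs bounded by the smooth fibres $L_u$ define open Gromov-Witten invariants $\tO(\gamma;u)\in\mathbb{Q}$ with the following properties.
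\begin{enumerate}
\item They satisfy the support property and the Kontsevich-Soibelman wall-crossing formula.
\item Near a general singular fibre, the only contributions of small area are $\tO(d\delta;u)=\kappa(-1)^{d-1}/d^2$. Here $\delta$ is the thimble and $\kappa$ is the coefficient in the Picard-Lefschetz formula. No other wall-crossing structure has these initial data.
\item Over a general pencil in $B$, they coincide with the finite weighted counts $\tO^{trop}$ of tropical discs.
\end{enumerate}
\end{thm}

The theorem covers the Beauville-Mukai systems, which are compact examples in every even complex dimension. For Hitchin systems we obtain the following. Its first part is the higher-dimensional form of Lin's open Gopakumar-Vafa conjecture \cite[Section 4.2]{L2}, and its second part is the conjectured equality with Donaldson-Thomas invariants.

\begin{thm}(=Theorems \ref{hitchin} and \ref{DT})
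Let $X$ be the moduli space of stable $SL_r$-Higgs bundles of degree coprime to $r$ on a curve of genus $g\geq2$, with $(r,g)\neq(2,2)$. The invariants $\Omega(\gamma;u)$, obtained from $\tO$ by removing multiple covers, are integers for generic $u$. If $r=2$ and $q$ is a generic quadratic differential, then
\[
\Omega(\gamma;q)=N(\gamma;q)-2N_c(\gamma;q).
\]
Here $N$ counts the saddle connections of class $\gamma$ between distinct zeros of $q$, and $N_c$ counts the cylinders of class $\gamma$. The right hand side is the Donaldson-Thomas invariant computed by Haiden \cite{Ha}.
\end{thm}

We follow Lin in defining the invariants from Floer-theoretic wall-crossing maps, and we take the foundations of these maps from Fukaya \cite{F}, Tu \cite{T} and Yuan \cite{Y1,Y2}. In dimension two, Lin follows the attractor flow of Denef \cite{D} down to a singular fibre and uses Kodaira's classification. In higher dimensions the flow may run into the singularities of the discriminant. The fibres there are not classified, and infinitely many classes can have arbitrarily small area nearby. For this reason, even the tropical construction in \cite{KS4} depends on finiteness assumptions; see also \cite{W}.

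Our main observation is that these fibres never have to be examined. Given two wall-crossing structures, let $M(u)$ be the least area of a class, of any phase, on which they differ at $u$. Then $-\log M$ is plurisubharmonic. If the initial data agree, it extends across the general points of the discriminant. It then extends across the remaining set of codimension two automatically, and the maximum principle shows that the two structures agree.

Our tropical discs lie on a complex curve in $B$ that avoids the set of codimension two. We do not prove that the attractor trees of \cite{KS4} in the whole base are finite in number. Whenever they do define a wall-crossing structure with the above initial data, uniqueness identifies it with ours.

Section \ref{sec:fib} describes the fibrations and their general singular fibres. Section \ref{sec:trop} contains the maximum principle and the tropical counts. In Section \ref{sec:floer} we construct the open Gromov-Witten invariants, compute the initial discs and prove the correspondence. Section \ref{sec:ex} treats the examples.

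\section{Special Lagrangian Fibrations on HyperK\"ahler Manifolds}\label{sec:fib}

Let $(X,I,J,K)$ be a simply connected hyperK\"ahler manifold of complex dimension $2n\geq4$, with $H_2(X,\Z)$ finitely generated. Let $\Omega=\omega_J+i\omega_K$ and set
\[
J_\theta=\cos\theta\, J+\sin\theta\, K,\qquad \omega_\theta=\re(e^{-i\theta}\Omega).
\]
Let $\pi:X\to B$ be a proper surjective $I$-holomorphic map with connected fibres, whose general fibre is Lagrangian for $\Omega$. We assume that we are in one of two cases.
\begin{itemize}
\item \emph{The compact case:} $B=\PP^n$. For a projective irreducible holomorphic symplectic manifold, this is the only possible smooth base \cite{Hw}.
\item \emph{The conical case:} $B=\C^n$ has a linear $\C^*$-action with positive weights, which lifts to $X$ and acts on $\Omega$ with weight $\ell>0$. Moreover, some proper function $X\to[0,\infty)$ is plurisubharmonic for every $J_\theta$.
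\end{itemize}
Let $\Delta$ be the set of critical values and $B_0=B\setminus\Delta$. For $u\in B_0$, the fibre $L_u$ is a complex torus. It is special Lagrangian in $(X,J_\theta,\omega_\theta)$ for every $\theta$, so its Maslov class vanishes. We assume that the fibres carry a polarization $\la\,,\ra$, viewed as a flat, integral, non-degenerate skew form on $H_1(L_u,\Z)$.

\subsection{The Charge Lattice}
The central charge $Z_\gamma(u)=\int_\gamma\Omega$ of $\gamma\in H_2(X,L_u;\Z)$ is a locally defined holomorphic function on $B_0$. Its differential depends only on $\partial\gamma$, and this gives an $\R$-linear isomorphism
\begin{equation}\label{dZ}
H_1(L_u,\R)\cong T_u^*B,\qquad \alpha\mapsto dZ_\alpha .
\end{equation}
We identify two classes if their central charges agree as functions. The result is a local system of lattices $\Gamma$ on $B_0$, with a surjection $\partial:\Gamma_u\to H_1(L_u,\Z)$. We pull back $\la\,,\ra$ and the elements of $H^1(L_u,\R)$ to $\Gamma_u$. A non-constant $J_\theta$-holomorphic stable disc of class $\gamma$ satisfies
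\begin{equation}\label{phase}
Z_\gamma(u)=e^{i\theta}\cdot\mathrm{Area}.
\end{equation}
We therefore call $|Z_\gamma(u)|$ the \emph{area} and $\arg Z_\gamma(u)$ the \emph{phase} of any class. For fixed $\theta$, the walls $\im(e^{-i\theta}Z_\gamma)=0$ are hyperplanes of the complex affine structure.

A phase $\theta$ is \emph{free} at $u$ if no class has $Z_\gamma(u)\in e^{i\theta}\R_{>0}$. All but countably many phases are free. A point $u$ is \emph{generic} if $\gamma$ and $\gamma'$ are proportional whenever $\partial\gamma\neq0$ and $Z_\gamma(u),Z_{\gamma'}(u)$ are linearly dependent over $\R$. Generic points are dense, by (\ref{dZ}) and Baire's theorem.

\subsection{Focus-Focus Fibres}
\begin{definition}
A point $b\in\Delta$ is a focus-focus point if $\Delta$ is a smooth hypersurface near $b$ and, at every critical point over $b$, the map $d\pi$ has rank $n-1$ and the Hessian $\mathrm{Sym}^2\ker d\pi\to\operatorname{coker}d\pi$ has rank two.
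\end{definition}
The local model is $\pi=(xy,w_2,\dots,w_n)$. For $n=1$ these would be the fibres of type $I_k$. \emph{Throughout the paper we assume that there is a closed analytic subset $\Delta_2\subset\Delta$, of codimension at least two in $B$, such that all points of $\Delta\setminus\Delta_2$ are focus-focus.} Nothing is assumed about the fibres over $\Delta_2$.

Fix a focus-focus point $b$ and a phase $\theta$, and put $m=2n-2$. At a critical point over $b$, the Hessian descends to a non-degenerate complex quadratic form on the symplectic reduction of $\ker d\pi$. For the real integrable system $(X,\omega_\theta,\pi)$, the point is thus non-degenerate of rank $m$, with one focus-focus block. The orbit of each such point is open in the compact critical set of the fibre. Hence there are finitely many critical orbits, say $k$, and they are compact.

On $\C^2\times T^*(S^1)^m$ take coordinates $(x,y,q,p)$ and the standard symplectic form. Put
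\[
\mu=\tfrac12(|x|^2-|y|^2),\qquad \nu=\im(xy),\qquad N(r)=\{|\mu|,\,|xy|,\,|p|<r\}.
\]
By the normal form theorem of Miranda-Zung \cite{MZ} (see also \cite{VNW}), the critical orbits have disjoint neighborhoods $N_1,\dots,N_k$ symplectomorphic to $N(r)$, on each of which $\pi$ is $(\mu,\nu,p)$ in suitable smooth coordinates centered at $b$. There is no twisting group, since there is no hyperbolic block.

For $u\in B_0$ near $b$, let $\delta_i$ be the generator of $H_2(N_i,L_u\cap N_i)\cong\Z$ whose boundary is an orbit of $(e^{i\tau}x,e^{-i\tau}y)$. Let $\phi_i\in H^1(L_u,\Z)$ be dual to the hypersurface $Y_i=L_u\cap N_i\cap\{\re(xy)=0\}$, co-oriented by increasing $\re(xy)$.

\begin{lem}\label{PL}
After replacing $(x,y)$ by $(y,x)$ or $(x,-y)$, or both, in some charts, the following hold near $b$.
\begin{enumerate}
\item All $\delta_i$ define the same class $\delta\in\Gamma_u$, and $t=Z_\delta$ extends to a holomorphic defining function of $\Delta$. In each chart, $\re(e^{-i\theta}t)=2\pi\mu$ and $\partial_\nu\im(e^{-i\theta}t)>0$.
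\item $\phi:=\sum_i\phi_i=\kappa\la\delta,\cdot\ra$ for a non-zero rational number $\kappa$.
\item The counterclockwise monodromy is $\gamma\mapsto\gamma+\phi(\gamma)\delta$, and the function $Z_\gamma-\frac{\phi(\gamma)}{2\pi i}\,t\log t$ extends holomorphically across $\Delta$.
\end{enumerate}
\end{lem}
\begin{proof}
In each chart $\Delta=\{\mu=\nu=0\}$. The function $Z_{\delta_i}$ is single valued and tends to zero along $\Delta$, because $\delta_i$ is represented by a shrinking disc. It therefore extends holomorphically. Since $\omega_\theta(\delta_i)=2\pi\mu$, it is a defining function of $\Delta$, and so $\partial_\nu\im(e^{-i\theta}Z_{\delta_i})\neq0$.

Each $Y_i$ is a free orbit of the torus action generated by $\mu$ and $p$. These functions come from $B$, so $Y_i$ is a translate of a subtorus of $L_u$. The $Y_i$ are disjoint, hence parallel. For $\alpha\in H_1(Y_i,\Z)$, the form $\re(e^{-i\theta}dZ_\alpha)/2\pi$ is the corresponding integral combination of $d\mu$ and the $dp_j$. It restricts to zero on $\Delta$ exactly when $\alpha\in\Z\partial\delta_i$. This description does not involve $i$, so $\partial\delta_i=\pm\partial\delta_j$. As the central charges vanish on $\Delta$, we get $\delta_i=\pm\delta_j$. The two substitutions adjust the signs, and (1) follows.

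The functions $\mu$ and $p$ Poisson commute with $\re(xy)$, while $\{\nu,\re(xy)\}$ is a fixed non-zero multiple of $|x|^2+|y|^2$. So the Hamiltonian vector field of $\im(e^{-i\theta}t)$ crosses all $Y_i$ with the same sign. It is translation invariant on $L_u$, so the $\phi_i$ are equal and $\phi\neq0$.

The family of fibres is trivial outside the $N_i$. In $N_i$, consider the path across $L_u\cap N_i$ on which $x>0$, $q$ is constant and $\re(xy)$ increases. It depends continuously on $(\mu,\nu)$ away from the ray $\{\mu\leq0,\nu=0\}$. Along it, $\arg y$ changes by $\pi$ just below this ray and by $-\pi$ just above it. So a counterclockwise turn adds $\partial\delta$ to the path. The variation of a relative class is supported in the $N_i$, and this gives the monodromy formula. The monodromy preserves $\la\,,\ra$, which forces $\phi\wedge\la\delta,\cdot\ra=0$ and proves (2).

Finally, $\omega_\theta(\gamma)$ is bounded on sectors in $t$. Indeed, $\omega_\theta$ has a bounded primitive on $N_i$, and the part of $\partial\gamma$ in $N_i$ can be chosen of bounded length. So the single valued function in (3) has a removable singularity.
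\end{proof}

\begin{lem}\label{noflat}
In the compact case, the local system $H^1(L_u,\R)$ has no non-zero flat section over $B_0$.
\end{lem}
\begin{proof}
Write the section as $\la\alpha,\cdot\ra$. Then $\phi(\alpha)=0$ at every focus-focus point, so $dZ_\alpha$ extends across these points by Lemma \ref{PL}. By Hartogs' theorem it extends to a holomorphic $1$-form on $\PP^n$. Hence it vanishes, and $\alpha=0$.
\end{proof}

\section{Tropical Geometry}\label{sec:trop}

\subsection{Wall-Crossing Structures}
For $\gamma\in\Gamma_u$ and $v\in H^1(L_u,\R)$, let $z^\gamma v$ denote the derivation $z^\alpha\mapsto v(\alpha)z^{\alpha+\gamma}$ of $\R[\Gamma_u]$. These derivations span a Lie algebra. The Hamiltonian ones, $e_\gamma=z^\gamma\la\gamma,\cdot\ra$, span a subalgebra:
\[
[e_\gamma,e_{\gamma'}]=\la\gamma,\gamma'\ra e_{\gamma+\gamma'}.
\]
Given elements $a_u(\gamma)\in H^1(L_u,\R)$, for $u\in B_0$ and $0\neq\gamma\in\Gamma_u$, put
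\begin{equation}\label{K}
\K_\theta(u)=\exp\Big(\sum_{\arg Z_\gamma(u)=\theta}z^\gamma a_u(\gamma)\Big),\qquad
\Theta_V(u)=\prod_{\theta\in V}\K_\theta(u).
\end{equation}
Here $V$ is a closed interval of phases of length less than $\pi$. In ordered products, larger phases always stand on the left. The next definition is that of a continuous family of stability data \cite[Section 2.3]{KS2}. Condition (W1) makes every coefficient in (\ref{K}) a finite sum.

\begin{definition}
The collection $a$ is a wall-crossing structure if the following hold.
\begin{enumerate}
\item[(W1)] (Support property.) Locally on $B_0$ there is a flat norm on $\Gamma\otimes\R$ such that $\|\gamma\|\leq|Z_\gamma(u)|$ whenever $a_u(\gamma)\neq0$.
\item[(W2)] (Wall-crossing formula.) If the ends of $V$ are free at $u_0$, then each coefficient of $\log\Theta_V(u)$ is constant in some neighborhood of $u_0$.
\end{enumerate}
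It is standard if every focus-focus point has a neighborhood $U$ and a constant $\lambda>0$ such that, for $u\in U\setminus\Delta$ and $|Z_\gamma(u)|<\lambda$,
\begin{equation}\label{standard}
a_u(\gamma)=\begin{cases}\kappa\frac{(-1)^{d-1}}{d^2}\la\gamma,\cdot\ra&\text{if }\gamma=d\delta,\ d\in\Z\setminus\{0\},\\ 0&\text{otherwise.}\end{cases}
\end{equation}
\end{definition}

The coefficients (\ref{standard}) with $d>0$ are those of the transformation $z^\alpha\mapsto z^\alpha(1+z^\delta)^{\phi(\alpha)}$. We use (W2) in the following local form.

\begin{lem}\label{local}
Let $a$ be a wall-crossing structure. Fix $u_0$, $\theta$ and $A>0$. Let $P$ be the finite set of classes of phase $\theta$ at $u_0$ with $\|\gamma\|\leq|Z_\gamma(u_0)|\leq A$. For $u$ near $u_0$,
\begin{equation}\label{factor}
\exp\Big(\sum_{\gamma\in P}z^\gamma a_{u_0}(\gamma)\Big)=\prod_\vartheta\exp\Big(\sum_{\gamma\in P,\ \arg Z_\gamma(u)=\vartheta}z^\gamma a_u(\gamma)\Big)
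\end{equation}
modulo classes with $|Z_\gamma(u_0)|>A$. In particular, for $\gamma\in P$, the difference $z^\gamma(a_u(\gamma)-a_{u_0}(\gamma))$ is a Lie polynomial in the $z^{\gamma'}a_{u_0}(\gamma')$ with $|Z_{\gamma'}(u_0)|<|Z_\gamma(u_0)|$. Its coefficients are rational and depend only on the order of the phases at $u$.
\end{lem}
\begin{proof}
Choose a short interval $V$ around $\theta$, with free ends, such that every class with $\|\gamma\|\leq2A$ whose phase at $u_0$ lies in $V$ has phase $\theta$. For $u$ near $u_0$, the coefficients of $\log\Theta_V(u)$ at elements of $P$ involve only classes with phase in $V$ and $\|\gamma\|\leq|Z_\gamma(u)|\leq2A$. These are closed conditions on finitely many classes. So, for $u$ close enough, such a class satisfies them at $u_0$ too, and has phase $\theta$ there. If a sum of such classes lies in $P$, then every summand does. Now (\ref{factor}) follows from (W2). The last assertion follows from the Baker-Campbell-Hausdorff formula, by induction on the area.
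\end{proof}

\subsection{A Maximum Principle}
Let $E$ be a closed subset of the total space of $\Gamma\setminus\{0\}$, and put
\[
M(u)=\inf\{|Z_\gamma(u)|:(u,\gamma)\in E\}\in[0,\infty].
\]
We call $(u,\gamma)\in E$ \emph{lightest} if $|Z_\gamma(u)|=M(u)$.

\begin{prop}\label{max}
Assume that
\begin{enumerate}
\item[(i)] the inequality in (W1) holds on $E$, locally over $B_0$;
\item[(ii)] every lightest point is an interior point of $E$;
\item[(iii)] $M$ has a positive lower bound near each focus-focus point.
\end{enumerate}
Then either $E$ is empty, or we are in the compact case and there is a class $\gamma$ with $\partial\gamma=0$ such that $(u,\gamma)$ is a lightest point of $E$ for every $u\in B_0$.
\end{prop}
\begin{proof}
Suppose $E\neq\emptyset$. By (i), the part of $E$ of area at most $A$ is proper over $B_0$. So $M$ is positive and lower semicontinuous, and the infimum is attained where it is finite. If $(u_0,\gamma)$ is lightest, then (ii) gives
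\[
-\log M\geq-\log|Z_\gamma|\quad\text{near }u_0,
\]
with equality at $u_0$. The right hand side is pluriharmonic. Hence $-\log M$ satisfies the sub-mean value inequality on small circles, and it is plurisubharmonic on $B_0$.

By (iii) it is locally bounded above near $\Delta\setminus\Delta_2$, so it extends to $B\setminus\Delta_2$. Any plurisubharmonic function extends across an analytic set of codimension at least two, by Grauert-Remmert \cite{GR}. Thus $-\log M$ extends to a plurisubharmonic function on $B$.

In the conical case, take $u$ with $M(u)<\infty$. For $\rho>0$ we have $Z_\gamma(\rho\cdot u)=\rho^\ell Z_\gamma(u)$. The set of $\rho$ with $M(\rho\cdot u)\leq\rho^\ell M(u)$ contains $1$. It is closed by semicontinuity and open by (ii), so it is all of $\R_{>0}$. Then $-\log M$ is not bounded above near the origin, which is a contradiction.

In the compact case $M$ is constant. If $(u_0,\gamma)$ is lightest, then $|Z_\gamma|$ has a positive local minimum at $u_0$. So $Z_\gamma$ is constant, $\partial\gamma=0$, and $\gamma$ is a global section of $\Gamma$. The set of $u$ with $(u,\gamma)\in E$ is closed, and it is open by (ii). It is therefore $B_0$.
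\end{proof}

A \emph{quadratic refinement} is a flat map $\sigma:\Gamma\to\{\pm1\}$ with $\sigma(\gamma+\gamma')=(-1)^{\la\gamma,\gamma'\ra}\sigma(\gamma)\sigma(\gamma')$.

\begin{thm}\label{unique}
There is at most one standard wall-crossing structure. If $a$ is one, it has the following properties.
\begin{enumerate}
\item $z^\gamma a_u(\gamma)=\tO(\gamma;u)e_\gamma$ for real numbers $\tO(\gamma;u)$, which we take to be zero if $\partial\gamma=0$.
\item Suppose that $\kappa\in\Z$ and $\sigma(\delta)=-1$ at all focus-focus points, for some quadratic refinement $\sigma$. Then for generic $u$, the numbers $\Omega(\gamma;u)$ defined by
\begin{equation}\label{multiple}
\tO(\gamma;u)=-\sigma(\gamma)\sum_{d|\gamma}\frac{\Omega(\gamma/d;u)}{d^2}
\end{equation}
are integers.
\end{enumerate}
\end{thm}
\begin{proof}
We apply Proposition \ref{max} three times. Each time, (i) follows from (W1) and (iii) follows from (\ref{standard}).

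Let $a,a'$ be standard, and let $E$ be the closure of the set where they differ. Let $(u_0,\gamma)$ be lightest. The two structures agree at $u_0$ on all classes of smaller area. By Lemma \ref{local}, $a_u(\gamma)-a'_u(\gamma)$ is constant near $u_0$. The constant is non-zero since $(u_0,\gamma)\in E$, and this proves (ii). In the second alternative of Proposition \ref{max}, this difference would be a non-zero flat section of $H^1(L_u,\R)$, contrary to Lemma \ref{noflat}. So $a=a'$.

For (1), let $E$ be the closure of the set where $a_u(\gamma)\notin\R\la\gamma,\cdot\ra$. Since the $e_\gamma$ span a subalgebra, the same argument applies to $a_u(\gamma)$ modulo $\R\la\gamma,\cdot\ra$.

For (2), note that (\ref{multiple}) means $\K_\theta(u)=\prod_\gamma T_\gamma^{\Omega(\gamma;u)}$, where
\[
T_\gamma:z^\alpha\mapsto z^\alpha(1-\sigma(\gamma)z^\gamma)^{\la\gamma,\alpha\ra}.
\]
We use the integrality theorem of Kontsevich-Soibelman \cite[Section 6]{KS3}, in its quasi-classical form. It says that if a product of integral powers of the $T_\gamma$, with $\gamma$ in a strictly convex cone, is rewritten as an ordered product for a generic central charge, then the exponents are again integers.

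Let $E$ be the closure of the set of $(u,\gamma)$ with $u$ generic and $\Omega(\gamma;u)\notin\Z$. Let $(u_0,\gamma)$ be lightest, and apply Lemma \ref{local} with $A=|Z_\gamma(u_0)|$. Two generic points $u,u'$ near $u_0$ give two ordered factorizations of one element. The factors of area $A$ are central, and all other factors have integral exponents. Hence $\Omega(\gamma;u)-\Omega(\gamma;u')\in\Z$. So $\Omega(\gamma;u)\notin\Z$ for all generic $u$ near $u_0$, which proves (ii). As $\partial\gamma\neq0$ on $E$, the set $E$ is empty.
\end{proof}

\subsection{Scattering Diagrams and Tropical Discs}
We now give a finite procedure that computes a standard wall-crossing structure.

\begin{definition}
A pencil is a holomorphic map $f:C\to B\setminus\Delta_2$, transverse to $\Delta$, of the following kind. In the compact case it is a line. In the conical case $C=\C$, the map $f$ is polynomial, and $s^{-1}\cdot f(s)$ tends to a point of $B_0$ as $s\to\infty$. We also require that, at some point of $C_0=f^{-1}(B_0)$, the covectors $f^*dZ_\alpha$ and $f^*dZ_\beta$ are independent over $\R$ for all independent $\alpha,\beta\in H_1(L_u,\Z)$.
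\end{definition}

Every $u\in B_0$ lies on a pencil. One takes a very general line through $u$, or a very general polynomial map with $f(0)=u$ whose components have degrees equal to the weights. By (\ref{dZ}), the last condition excludes only a null set of tangent vectors at $u$. The set $C\setminus C_0$ is finite, and we call its elements \emph{singular points}. Near each of them $t=Z_\delta$ is a coordinate on $C$, and
\begin{equation}\label{expansion}
Z_\gamma=h_\gamma(t)+\frac{\phi(\gamma)}{2\pi i}\,t\log t,\qquad h_\gamma\text{ holomorphic}.
\end{equation}

For a phase $\theta$, let
\[
R=\{(s,\gamma): s\in C_0,\ \gamma\in\Gamma_{f(s)},\ Z_\gamma\in e^{i\theta}\R_{>0}\}.
\]
We call the components of $R$ \emph{lines}. The phase $\theta$ is \emph{regular} if two conditions hold.
\begin{itemize}
\item The set $e^{i\theta}\R\setminus\{0\}$ contains no critical value of any $Z_\gamma\circ f$ (constant central charges included), and none of the numbers $h_\gamma(0)$.
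\item Lines of non-proportional classes meet only at isolated points.
\end{itemize}
All but countably many phases are regular. This is clear for the first condition. For the second, suppose $\partial\gamma,\partial\gamma'$ are independent. Then $Z_\gamma/Z_{\gamma'}$ is not a real constant on $C$, so it is real only on countably many analytic arcs. We exclude $\theta$ if $Z_\gamma$ has constant phase $\theta$ on one of them. If $\partial\gamma,\partial\gamma'$ are dependent and $\gamma,\gamma'$ are not, the first condition prevents the lines from meeting.

Let $\theta$ be regular. Then $R$ is a $1$-manifold on which the area is a local coordinate, and we orient it by increasing area. Define $c_{in}$ on $R$ to be $\kappa(-1)^{d-1}/d^2$ on the lines of class $d\delta$ in a small disc around each singular point, and zero elsewhere.

\begin{definition}\label{diagram}
A complete scattering diagram of phase $\theta$ on $C$ is a real function $c$, defined and locally constant outside a closed discrete subset of $R$, with the following properties.
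\begin{enumerate}
\item For every $A$, we have $c=c_{in}$ on $\{|Z|\leq A\}$ outside a compact subset of $R$.
\item Let $s\in C_0$ and $A>0$, and go around a small circle about $s$. At each crossing with a line of class $\gamma$ through $s$, compose on the left with $\exp(\pm c\,e_\gamma)$, where the sign is $+$ if $\im(e^{-i\theta}Z_\gamma)$ decreases. The result is the identity modulo classes of area greater than $A$ at $s$.
\end{enumerate}
Functions that agree outside a discrete set are identified.
\end{definition}

Let $c^-(\gamma)$ and $c^+(\gamma)$ be the values of $c$ just before and just after $(s,\gamma)$. The circle crosses the line of $\gamma$ twice, in opposite directions. As in \cite{KS1}, induction on the area turns (2) into a rule
\begin{equation}\label{vertex}
c^+(\gamma)=c^-(\gamma)+\sum_{j\geq2}\ \sum_{\gamma_1+\dots+\gamma_j=\gamma}N_s(\gamma_1,\dots,\gamma_j)\,c^-(\gamma_1)\cdots c^-(\gamma_j).
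\end{equation}
The inner sum is over unordered collections with $(s,\gamma_i)\in R$. The rational numbers $N_s$ depend only on the pairings and on the cyclic order of the half-lines at $s$. They vanish if all $\la\gamma_i,\gamma_{i'}\ra$ do. For two transverse lines, $N_s=\pm\la\gamma_1,\gamma_2\ra$.

There is at most one complete scattering diagram. If two differ, then by (1) the closure of the set where they differ has a point $(s,\gamma)$ of least area. All values $c^-$ in (\ref{vertex}) agree there, and hence so does $c^+(\gamma)$. This is a contradiction.

If the diagram exists, we write $\tO^{trop}(\gamma;s)=c(s,\gamma)$. By (1) it has finitely many jumps of area at most $A$. It is obtained from $c_{in}$ by applying (\ref{vertex}) at these points in order of increasing area. Thus $\tO^{trop}(\gamma;s)$ is a finite sum over \emph{tropical discs}. These are trees rooted at $(s,\gamma)$, whose edges run along lines in the support of $c$, whose classes add at the vertices, and whose leaves end at singular points. A vertex has weight $N_s$, and a leaf of class $d\delta$ has weight $\kappa(-1)^{d-1}/d^2$.

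\begin{thm}\label{pencil}
Let $a$ be a standard wall-crossing structure, $f$ a pencil and $\theta$ a regular phase. Then $c(s,\gamma)=\tO(\gamma;f(s))$ is a complete scattering diagram.
\end{thm}
\begin{proof}
After multiplying $\Omega$ by a unit complex number, we may take $\theta=0$.

\emph{Step 1: property (2).} Let $g$ be the left hand side of (\ref{factor}) for $u_0=f(s)$. At a nearby point $s'$, group the factors of (\ref{factor}) as $g=g_+g_0g_-$, according to the sign of $\im Z_\gamma(s')$. This factorization is unique and depends only on these signs. The signs are constant along each half-line near $s$, so $c$ is constant there too. When $s'$ crosses a half-line with $\im Z_\gamma$ decreasing, $g_-$ is replaced by $g_0g_-$. After a full turn $g_-$ returns to its original value. This proves (2), and hence (\ref{vertex}).

\emph{Step 2: away from the singular points.} Let $\Sigma\subset R$ be the support of $c$. By (W1), the part of $\Sigma\cap\{|Z|\leq A\}$ over a compact subset of $C_0$ is compact. In the conical case, the action of $\R_{>0}$ preserves all phases, so it preserves $a$ by Lemma \ref{local}. For large $s$, the point $|s|^{-1}\cdot f(s)$ stays in a compact subset of $B_0$. So the areas of the points of $\Sigma$ over $s$ tend to infinity with $s$. It remains to prove (1) near a singular point.

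\emph{Step 3: near a singular point.} Call a class \emph{foreign} if it is not in $\Z\delta$. By (\ref{standard}), the foreign points of $\Sigma$ near $t=0$ have area at least $\lambda$. We claim that for every $A$, no foreign point of $\Sigma$ of area at most $A$ lies over a sufficiently small disc about $t=0$. This holds for $A<\lambda$. Assume that it holds for $A-\lambda$ on a closed disc $D$. Let $\Sigma_A$ be the set of foreign points of $\Sigma$ over $D$ of area at most $A$. It suffices to show that $\Sigma_A$ is compact.

Consider a non-zero term of the sum in (\ref{vertex}), for a foreign class $\gamma$ of area at most $A$ over $D$. If two of the $\gamma_i$ were foreign, both would have area at most $A-\lambda$, which is excluded. So exactly one is foreign, and it lies in $\gamma+\Z\delta$. The others are multiples of $\delta$. It follows that $t$ is real and $\phi(\gamma)\neq0$.

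Fix a foreign coset $\gamma+\Z\delta$; it is preserved by the monodromy. By (\ref{expansion}), its central charges are
\[
Z=h(t)+\frac{\phi(\gamma)}{2\pi i}\,t\log t+jt,\qquad j\in\Z,\quad|\arg t|\leq\pi .
\]
By regularity, either $h(0)=0$ or $\im h(0)\neq0$. For real $t$,
\[
\im Z=\im h(t)-\frac{\phi(\gamma)}{2\pi}\,t\log|t|.
\]
If $\phi(\gamma)\neq0$, this is non-zero for small $t\neq0$, whatever $j$ is. Then over a smaller closed disc $D'$, the lines of the coset avoid the real axis. If $\phi(\gamma)=0$, take $D'=D$. In both cases, $c$ and $j$ are constant along each segment of a line of the coset that lies over $D'$ and has area at most $A$.

Start at a point of $\Sigma_A$ in this coset over $D'$, and follow its line backwards. While it stays over $D'$, we have $c\neq0$ and hence $Z\in[\lambda,A]$. The line cannot accumulate at $t=0$, since $h(0)\notin[\lambda,A]$. So it reaches $\partial D'$, and this bounds $|j|$ in terms of $A$, $D'$ and the coset. For bounded $j$, the function $Z$ tends uniformly to $h(0)$ as $t\to0$. So the starting point is not close to $t=0$. Thus the part of $\Sigma_A$ in each coset is compact.

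If this part is non-empty, take a point of least area in it. This point lies over $\partial D$. Otherwise (\ref{vertex}) would give an incoming half-line in the same coset with $c\neq0$, and it contains points of smaller area. By (W1), only finitely many cosets meet $\Sigma_A$ over $\partial D$. So $\Sigma_A$ is compact, and the claim is proved.

Multiples of $\delta$ pair trivially with each other. By the claim and (\ref{vertex}), $c$ has no jump of area at most $A$ near $t=0$. So it equals $c_{in}$ there by (\ref{standard}). This proves (1).
\end{proof}

Outside countably many arcs in $C_0$, all classes with $\partial\gamma\neq0$ have regular phase and no jump occurs. Equation (\ref{factor}) recovers $a_{u_0}$ from its values at such nearby points. Hence the tropical counts determine every $\tO(\gamma;u_0)$, and these numbers are rational.

\section{Floer Theory and the Correspondence Theorem}\label{sec:floer}

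\subsection{$A_\infty$ Structures and Wall-Crossing Maps}
We recall the results from Floer theory that we use. Let $(Y,\omega)$ be closed or convex at infinity. Let $L\subset Y$ be a Lagrangian torus with its translation invariant spin structure. Write $z^\beta=T^{\omega(\beta)}z^{\partial\beta}$, where $T$ is the Novikov variable. A tame almost complex structure is \emph{semipositive} if it has no stable disc of negative Maslov index.

Such a structure, together with auxiliary choices, defines $A_\infty$ operations $\mathfrak{m}_{k,\beta}$ on $H^*(L,\R)$. One writes $\sum\mathfrak{m}_{0,\beta}z^\beta=W\cdot1+Q$, where $W$ is the superpotential and the obstruction $Q$ has values in $H^2(L)$. A path $J^s$ of semipositive structures gives a pseudo-isotopy, hence an $A_\infty$ homomorphism $\mathfrak{f}$ from the algebra of $J^1$ to that of $J^0$. Its wall-crossing map is
\[
F_{J^0J^1}:z^\alpha\mapsto z^\alpha\exp\Big(\sum_\beta\mathfrak{f}_{0,\beta}(\partial\alpha)z^\beta\Big),
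\]
where the sum is over classes of Maslov index zero.

\begin{thm}\cite{F,FOOO,T,Y1,Y2}\label{floer}
These maps have the following properties.
\begin{enumerate}
\item[(F1)] If $Q=0$ at one end of the path, then $Q=0$ at the other end, and $F_{J^0J^1}(W_0)=W_1$.
\item[(F2)] If the Maslov class of $L$ vanishes and $Q=0$, then $F_{J^0J^1}$ depends only on the two ends and the choices made there. Moreover, $F_{J^1J^2}\circ F_{J^0J^1}=F_{J^0J^2}$.
\item[(F3)] If $\mathfrak{f}_{0,\beta}\neq0$, then $\beta$ is a sum of classes of non-constant stable discs, each holomorphic for some $J^s$.
\item[(F4)] The map $F$ is constructed by induction on area from the moduli spaces of discs, with their Kuranishi structures, orientations and evaluation maps to $L$. It is therefore natural under diffeomorphisms, and its coefficients do not depend on the taming form (Fukaya's trick). Modulo $T^\lambda$, it involves only $L$ and the germ of $(Y,L,J^s)$ along the stable discs of area less than $\lambda$.
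\end{enumerate}
\end{thm}
The pseudo-isotopies are constructed in \cite{F,FOOO}, and the formula for $F$ is from \cite{T}. For (F1) and (F2) see \cite{Y1} and \cite[Section 4]{Y2}.

\subsection{Open Gromov-Witten Invariants}
We apply this to $L_u\subset(X,\omega_{\theta_0})$. The structure $J_\theta$ is tame for $|\theta-\theta_0|<\pi/2$. In the conical case we only use structures that equal some $J_\theta$ outside a compact set. The plurisubharmonic exhaustion then confines the discs to a compact set.

If $\theta$ is free at $u$, there are no non-constant $J_\theta$-holomorphic stable discs, by (\ref{phase}). This observation is also the starting point of \cite{SV}. So $Q=0$, and (F2) applies. We always choose $\theta_0$ so that $\gamma\mapsto(\omega_{\theta_0}(\gamma),\partial\gamma)$ is injective on $\Gamma_u$, which excludes countably many values. The wall-crossing maps are then series in the $z^\gamma$ with $\gamma\in\Gamma_u$. They do not depend on $\theta_0$, by (F4).

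\begin{prop}\label{wcs}
There is a wall-crossing structure $a$ such that
\[
F_{J_{\theta_1}J_{\theta_2}}=\Theta_{[\theta_1,\theta_2]}(u)
\]
on $L_u$, whenever $\theta_1,\theta_2$ are free at $u$ and $0<\theta_2-\theta_1<\pi$.
\end{prop}
\begin{proof}
For $u$ near $u_0$, choose a smooth family of compactly supported diffeomorphisms $\psi_u$ of $X$, with $\psi_{u_0}=\mathrm{id}$ and $\psi_u(L_{u_0})=L_u$. Represent a basis of $H^2(X,L_{u_0};\R)$ by closed forms vanishing on $L_{u_0}$, and transport them by $\psi_u$. Their integrals over a disc in a fixed compact set are bounded by a constant times its area. So for a suitable norm, every $J_\theta$-holomorphic stable disc on $L_u$ satisfies
\begin{equation}\label{supp}
\|\gamma\|\leq|Z_\gamma(u)|,
\end{equation}
for all $\theta$ and all $u$ near $u_0$.

In particular, on a given fibre only finitely many phases carry discs of area at most $A$. By (F2) and (F3), the maps $F_{J_{\theta_1}J_{\theta_2}}$ converge coefficientwise as free phases $\theta_1<\theta<\theta_2$ tend to $\theta$. Call the limit $\K_\theta(u)$, and define $a$ by (\ref{K}). The limit involves only sums of classes of $J_\theta$-holomorphic discs, so (\ref{supp}) gives (W1). The product formula follows from (F2).

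For (W2), let $\theta_1,\theta_2$ be free at $u_0$ and fix $A$. By (\ref{supp}), there is a ball about $u_0$ over which no fibre bounds a disc of phase $\theta_1$ or $\theta_2$ and area at most $A$. After shrinking the ball, one form $\omega_{\theta_0}$ tames all $\psi_u^*J_\theta$ with $\theta\in V=[\theta_1,\theta_2]$. By (F4), the path $\theta\mapsto\psi_u^*J_\theta$ on $L_{u_0}$ computes $\Theta_V(u)$, up to terms that contain a disc of area greater than $A$. By (F3), the paths from $J_{\theta_i}$ to $\psi_u^*J_{\theta_i}$ over a radius of the ball give the identity up to such terms. Now (F2) gives $\Theta_V(u)=\Theta_V(u_0)$ up to such terms. As $A$ is arbitrary, (W2) follows.
\end{proof}

\subsection{The Initial Discs}
Next we compute the discs near a general singular fibre, including their multiple covers. The proof reduces to Auroux's comparison of the Chekanov and Clifford tori \cite[Section 5]{A}.

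\begin{prop}\label{initial}
The wall-crossing structure of Proposition \ref{wcs} is standard.
\end{prop}
\begin{proof}
Let $b$ be a focus-focus point. After rotating $\Omega$, we may take $\theta_0=0$. Use the charts $N_i\cong N(r)$ of Lemma \ref{PL} for $\theta=0$, with $r$ small, and let $N_i'\cong N(r/4)$. The functions $x,y$ and $\zeta_j=\sqrt{2(1+p_j)}\,e^{iq_j}$ embed $N(r)$ symplectically in $\C^{2n}$. Let $J_*$ be an $\omega_0$-tame structure that equals this standard complex structure on each $N_i$, and equals $J_0$ outside a compact set.

\emph{Step 1: a Hamiltonian isotopy.} Take $u$ near $b$ with $t(u)=2\pi\mu_0>0$. In $N_i$, the fibre $L_u$ is given by $\mu=\mu_0$, $p=\mathrm{const}$, and the condition that $w=xy$ lies on a segment $\im w=\nu_i$. Fix a function $\chi$ of $\re w$ that is supported in $(-r/2,r/2)$ and equals $1$ on $[-r/4,r/4]$. Fix a bump function $\chi_1\geq0$ supported in $(r/4,r/2)$. For $s_i\in[-\epsilon,\epsilon]$, replace the segment by the graph
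\[
\im w=\nu_i+(s_i-\nu_i)\chi+h\chi_1 .
\]
Here $h$ is chosen so that the signed area between the graph and the segment vanishes for the reduced symplectic form. This form has density $\frac12(\mu_0^2+|w|^2)^{-1/2}$, which is uniformly integrable. So $h$ is small when $\epsilon$ is, uniformly in $\mu_0$. We fix such an $\epsilon$, and take $u$ so close to $b$ that $|\nu_i|<\epsilon$.

We obtain Lagrangian tori $L_u(s)$, for $s=(s_1,\dots,s_k)$. They have zero flux from $L_u$, and are its images under Hamiltonian isotopies supported in the $N_i$. Pulling back by these isotopies, we regard a pair $(L_u(s),J')$ as a tame structure for $L_u$. Inside $N_i'$, the torus $L_u(s)$ coincides with a fibre of $\pi$ on which $\mu=\mu_0$ and $\nu=s_i$.

\emph{Step 2: small discs.} Consider a compact family of almost complex structures, consisting of all $J_\theta$ and a tame path from $J_0$ to $J_*$. Away from the critical locus of $\pi$, the fibres near $b$ and the tori $L_u(s)$ have uniformly bounded geometry. By the monotonicity lemma \cite[Sections 4.3 and 4.7]{S}, there is $\lambda>0$, independent of $u$ near $b$, with the following properties.
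\begin{enumerate}
\item[(a)] A non-constant stable disc of area less than $\lambda$, with boundary on one of these tori, lies in some $N_i'$. Its class is therefore a multiple of $\delta$.
\item[(b)] If $s_i=\pm\epsilon$, there is no such disc on $L_u(s)$ in $N_i'$.
\end{enumerate}
For (b), note that $L_u(s)\cap N_i'$ then stays a fixed distance from the critical locus.

By (a), $a_u(\gamma)=0$ if $|Z_\gamma(u)|<\lambda$ and $\gamma\notin\Z\delta$. Positive multiples of $\delta$ always have equal phases. So by (\ref{factor}), $a_u(d\delta)$ is a flat section over $\{0<|d\,t|<\lambda\}$, which is connected if we work in a polydisc about $b$. By the symmetry $\delta\mapsto-\delta$ we may assume $d>0$. It is now enough to prove, for $u$ as in Step 1 with $\mu_0$ arbitrarily small, that
\begin{equation}\label{goal}
\K_0(u)(z^\alpha)\equiv z^\alpha(1+z^\delta)^{\phi(\alpha)}\pmod{T^\lambda z^\alpha}.
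\end{equation}

\emph{Step 3: one orbit at a time.} For small free phases $\pm\eta$, we have $\K_0(u)\equiv F_{J_{-\eta}J_\eta}$ modulo $T^\lambda$. By (F2), we may compute this map along the path
\begin{align*}
(L_u,J_{-\eta})&\to(L_u(\epsilon),J_{-\eta})\to(L_u(\epsilon),J_*)\to(L_u(-\epsilon),J_*)\\
&\to(L_u(-\epsilon),J_\eta)\to(L_u,J_\eta),
\end{align*}
where $\pm\epsilon$ stands for $(\pm\epsilon,\dots,\pm\epsilon)$. A disc of area less than $\lambda$ on the first leg would be a $J_{-\eta}$-holomorphic disc, with class in $\Z\delta$, on a fibre with $\re t>0$ and $\im t\geq0$. This contradicts (\ref{phase}). The last leg is treated in the same way. The second and fourth legs have no such discs by (b). On the middle leg, move the $s_i$ one at a time. Then $\K_0(u)$ is congruent to a product of maps
\[
F_i:z^\alpha\mapsto z^\alpha\exp\Big(\sum_{d\geq1}v_d(\alpha)z^{d\delta}\Big),\qquad v_d\in H^1(L_u,\R),
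\]
where $F_i$ involves only discs in $N_i'$.

\emph{Step 4: the model.} Close up the graph of Step 1 by an arc outside $\{|w|<r\}$. This gives a Jordan curve which encloses the part of that disc above the graph. Fix a point $w_0$ enclosed by all these curves. Let $L'(s_i)\subset\C^{2n}$ be the torus on which $\mu=\mu_0$, $xy$ lies on the curve, and $p$ has the same value as on $L_u$. It agrees with $L_u(s)$ in $N(r)$. The complement of this common part is $(S^1)^{m+1}\times[0,1]$ in both tori. So the identification extends to an equivariant diffeomorphism, which preserves the spin structures.

Relative classes on $L'(s_i)$ are determined by the winding numbers of $x$, $xy-w_0$ and the $\zeta_j$ along their boundaries. Let $\delta,\beta,\beta_j$ be the dual basis. The Maslov index is twice the sum of the winding numbers of $xy-w_0$ and the $\zeta_j$ \cite[Lemma 3.1]{A}. So the standard complex structure is semipositive. On a disc of index zero, $xy$ and the $\zeta_j$ are constant. Such a disc is non-constant only if $xy=0$, and then it lies in $N(r/4)$. Discs of positive index leave $N(r/4)$. After decreasing $\lambda$ independently of $u$, they have area at least $\lambda$. By (F4), $F_i$ agrees modulo $T^\lambda$ with the wall-crossing map from $L'(\epsilon)$ to $L'(-\epsilon)$.

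For $s_i=-\epsilon$ the curve encloses the origin. It can be deformed to a circle centered at the origin, keeping the enclosed area and avoiding the origin. So $L'(-\epsilon)$ is Hamiltonian isotopic to a product torus, through tori with no discs of index zero. By \cite{CO}, its superpotential is
\[
z^\beta(1+z^\delta)+\sum_jz^{\beta_j}.
\]
For $s_i=\epsilon$ the curve does not enclose the origin, so $x$ has no zero on any disc. The superpotential is then a linear combination of $z^\beta$ and the $z^{\beta_j}$. Now apply (F1) and compare the cosets of $\Z\delta$. Modulo $T^\lambda$, we obtain
\[
\sum_dv_d(\beta)z^{d\delta}=\log(1+z^\delta),\qquad v_d(\beta_j)=0 .
\]

It remains to find $v_d(\delta)$. Since $m>0$, we may repeat the computation in the symplectic chart
\[
(e^{iq_1}x,\ e^{-iq_1}y,\ q,\ p_1-\mu,\ p_2,\dots,p_m).
\]
This does not change $\mu$, $xy$ or the tori $L_u(s)$. It changes $J_*$, but by (b) this does not affect $F_i$ modulo $T^\lambda$, provided the family in Step 2 includes a path between the two choices. The loop $\partial\beta_1$ is replaced by $\partial\beta_1\pm\partial\delta$. So $v_d(\delta)=0$.

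Since $\phi_i(\beta)=1$ and $\phi_i(\beta_j)=\phi_i(\delta)=0$, we have shown that $F_i(z^\alpha)\equiv z^\alpha(1+z^\delta)^{\phi_i(\alpha)}$. The product over $i$ is (\ref{goal}).
\end{proof}

\subsection{Correspondence Theorem}
\begin{thm}\label{main}
Let $\pi:X\to B$ be as in Section \ref{sec:fib}.
\begin{enumerate}
\item The wall-crossing maps of the fibres have the form
\[
\K_\theta(u)=\exp\Big(\sum_{\arg Z_\gamma(u)=\theta}\tO(\gamma;u)e_\gamma\Big),\qquad\tO(\gamma;u)\in\mathbb{Q}.
\]
The open Gromov-Witten invariants $\tO(\gamma;u)$ satisfy the support property and the Kontsevich-Soibelman wall-crossing formula.
\item They form the unique standard wall-crossing structure on $B_0$.
\item For every pencil $f$ and every regular phase, the complete scattering diagram exists. Away from its jumps,
\[
\tO(\gamma;f(s))=\tO^{trop}(\gamma;s).
\]
\end{enumerate}
\end{thm}
\begin{proof}
Propositions \ref{wcs} and \ref{initial} give a standard wall-crossing structure. Apply Theorem \ref{unique}, Theorem \ref{pencil} and the paragraph following its proof.
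\end{proof}

In particular, the invariants depend only on $B$, the central charges and the polarization. They do not depend on the hyperK\"ahler metric.

\section{Examples and Donaldson-Thomas Invariants}\label{sec:ex}

We use a standard fact about a family of integral curves near a member with one node \cite{CKV}. At a non-locally free torsion-free sheaf of rank one, the relative compactified Jacobian is locally $\{xy=\tau\}$ times a smooth factor. Here $\tau$ is the smoothing parameter of the node. If the total space is smooth, then $d\tau\neq0$, and we have a focus-focus point. The monodromy is the Dehn twist along the vanishing cycle of the curve. So this cycle is $\pm\partial\delta$, and $\kappa=1$ for the intersection pairing.

\subsection{Beauville-Mukai Systems}
Take a K3 surface with Picard group $\Z H$, where $H$ is ample and $H^2=2n-2\geq2$. Let $X$ be the relative compactified Jacobian of $|H|\cong\PP^n$, in any degree. It is a compact simply connected hyperK\"ahler manifold \cite{Mu}. All curves in $|H|$ are integral, and the general singular one has a single node. So Theorem \ref{main} applies with $\kappa=1$. The holomorphic discs in this manifold of real dimension $4n$ are counted by trees on a sphere, with leaves at the $6n+18$ nodal curves of a Lefschetz pencil.

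\subsection{Hitchin Systems}
Let $S$ be a compact Riemann surface of genus $g\geq2$, and let $r\geq2$ with $(r,g)\neq(2,2)$. Let $X$ be the moduli space of stable Higgs bundles of rank $r$, with trace-free Higgs field $\Phi$ and fixed determinant of degree coprime to $r$.

We recall its geometry from \cite{Hi1,Hi2,BNR}. It is a simply connected hyperK\"ahler manifold, with a proper Hitchin map to $B=\bigoplus_{j=2}^rH^0(S,K_S^j)$. The form $\Omega$ is exact and has weight one under the scaling of $\Phi$. The proper function $\|\Phi\|^2_{L^2}$ is, up to a positive factor, a K\"ahler potential for every $J_\theta$. So we are in the conical case. For $u\in B_0$, the fibre is a torsor over the Prym variety of the spectral curve $S_u$, and
\[
\Gamma_u=H_1(L_u,\Z)=\ker\big(H_1(S_u,\Z)\to H_1(S,\Z)\big).
\]
We polarize it by the intersection pairing of $S_u$. Up to a constant factor, $Z_\gamma$ is the period of the tautological $1$-form on $S_u$.

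Fix a square root of $K_S$. The pull-back of $K_S^{r/2}$ is a theta characteristic of $S_u$, varying continuously with $u$. It defines a flat quadratic refinement $\sigma$ on $H_1(S_u,\Z)$, and hence on $\Gamma$.

\begin{thm}\label{hitchin}
Theorem \ref{main} holds for $X$, with $\kappa=1$. For generic $u$, the invariants $\Omega(\gamma;u)$ of (\ref{multiple}) are integers. They do not depend on the degree.
\end{thm}
\begin{proof}
The bundle $K_S^r$ is very ample. So the general singular spectral curve is integral and has exactly one node \cite[Section 1]{KP}. The fact recalled above then applies to the Hitchin system for $GL_r$. The product $X\times T^*\mathrm{Jac}(S)$ is an \'etale cover of that system, compatibly with the Hitchin maps. Hence the general points of $\Delta$ are focus-focus for $X$ as well. The vanishing cycle lies in $\Gamma_u$, so $\kappa=1$.

The vanishing cycle is non-separating, so there is $\alpha\in H_1(S_u,\Z)$ with $\la\delta,\alpha\ra=1$. Monodromy invariance gives
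\[
\sigma(\alpha)=\sigma(\alpha+\delta)=-\sigma(\alpha)\sigma(\delta).
\]
Thus $\sigma(\delta)=-1$, and Theorem \ref{unique} gives integrality. The data $B$, $\Gamma$, $Z$ and $\la\,,\ra$ do not depend on the degree. The last assertion therefore follows from uniqueness.
\end{proof}

\subsection{From Holomorphic Discs to Donaldson-Thomas Invariants}
Let $r=2$ and $g\geq3$. Then $B_0$ is the set of holomorphic quadratic differentials $q$ with simple zeros. A saddle connection or a closed geodesic of the flat metric $|q|$ defines a class in $\Gamma_q$, up to sign. Let $N(\gamma;q)$ be the number of saddle connections of class $\pm\gamma$ between distinct zeros. Let $N_c(\gamma;q)$ be the number of maximal cylinders of class $\pm\gamma$.

Following the work of Bridgeland-Smith \cite{BS} on differentials with higher order poles, Haiden \cite[Theorems 1.1 and 1.2]{Ha} constructed a $3$-Calabi-Yau category on which these $q$ are stability conditions. He proved that for generic $q$ its numerical Donaldson-Thomas invariants are
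\[
\Omega^{DT}(\gamma;q)=N(\gamma;q)-2N_c(\gamma;q),
\]
and that they satisfy the wall-crossing formula of \cite{KS2}. Thus they are the generic values of a continuous family of stability data. The Lie algebra has a basis $x_\gamma$ with
\[
[x_\gamma,x_{\gamma'}]=(-1)^{\la\gamma,\gamma'\ra}\la\gamma,\gamma'\ra x_{\gamma+\gamma'}.
\]

\begin{thm}\label{DT}
For generic $q$ and all $\gamma\in\Gamma_q\setminus\{0\}$, we have $\Omega(\gamma;q)=\Omega^{DT}(\gamma;q)$.
\end{thm}
\begin{proof}
Restrict Haiden's family to $B_0$ and substitute $x_\gamma=\sigma(\gamma)e_\gamma$. This gives a wall-crossing structure, related to $\Omega^{DT}$ by (\ref{multiple}). The constant factor between the two central charges does not affect (W1) or (W2).

We check that our ordering convention matches the sign of the pairing. If $\la\gamma_1,\gamma_2\ra=1$, then (\ref{factor}) creates $\gamma_1+\gamma_2$ on the side where $\varepsilon=\arg(Z_{\gamma_2}/Z_{\gamma_1})$ is positive. Take two almost parallel saddle connections with one common zero and $\la\gamma_1,\gamma_2\ra=1$. Their lifts to $S_q$ cross at a point of cone angle $6\pi$. Measure angles from the outgoing ray of $\gamma_1$. The outgoing ray of $\gamma_2$ is at $2\pi+\varepsilon$, and the incoming ray of $\gamma_1$ is at $3\pi$. The third saddle connection exists when the angle $\pi-\varepsilon$ between them is less than $\pi$. This is the same side.

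By Theorem \ref{main}(2), it remains to show that this wall-crossing structure is standard. Let $q_0$ have one double zero and otherwise simple zeros. There is $\lambda>0$ such that, for $q$ near $q_0$, every curve of $|q|$-length less than $\lambda$ lies in a small coordinate disc. In a disc, a holomorphic quadratic differential has no closed geodesic, and two points are joined by at most one geodesic \cite[Section 14]{St}. So the only saddle connection or closed geodesic shorter than $\lambda$ is the shortest path between the two colliding zeros. Its class is $\pm\delta$.

Thus, among classes of small area, $\Omega^{DT}(\pm\delta;q)=1$ and all other invariants vanish. Since $\sigma(\delta)=-1$, this is (\ref{standard}) with $\kappa=1$ at generic points. By (\ref{factor}) it holds at the other points too.
\end{proof}

\end{document}
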